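\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\tmix}{T_{\rm mix}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\numberwithin{equation}{section}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\title[Ising droplets and the Lifshitz law]{Ising droplets, Glauber dynamics
and the Lifshitz law at positive temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

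\begin{document}

\begin{abstract}
We consider the Glauber dynamics of the Ising model at inverse temperature
$\beta$, in a cube of side $L$ of $\bbZ^d$, $d\ge3$, with plus boundary
conditions. The Lifshitz law predicts a mixing time $L^{2+o(1)}$ in the phase
coexistence region. An upper bound of this order was available only for
$\beta\ge C\log L$, where thermal excitations are absent and the problem
reduces to the dynamics of lozenge tilings.

We prove the upper bound $L^{2+o(1)}$ as soon as $\beta/\log\log L\to\infty$.
At a given low temperature, the Lifshitz exponent is thus valid, as an upper
bound and to any prescribed accuracy, up to sizes doubly exponential in
$\beta$. The proof uses no exact solvability. It rests on a continuous
translation of a tilted Ising interface by local moves.
\end{abstract}

\maketitle

\section{Introduction}

Fill a cube of side $L$ in $\bbZ^d$ with minus spins, surround it by plus
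spins, and run the Glauber dynamics of the Ising model at low temperature. The
droplet shrinks, and its lifetime governs the approach to equilibrium. In three
dimensions and at zero temperature, a corner of the droplet is a monotone
stepped surface, that is, a lozenge tiling, and a spin flip is a rotation of
three lozenges. This correspondence is one of the main motivations for the
study of lozenge dynamics in \cite{CMT,LT,LT2,AT}.

The expected behavior goes back to Lifshitz \cite{Lif}; see also
\cite{FH,Spohn}. On the time scale $\tau=t/L^2$, the height function $\phi$ of
the interface should satisfy
\begin{equation}\label{eq:mcf}
\partial_\tau\phi=\mu(\nabla\phi)\,{\rm div}\big[(\nabla\sigma)(\nabla\phi)\big],
\end{equation}
with $\sigma$ the surface tension and $\mu$ the mobility. To deduce a lifetime
of order $L^2$ one needs the interface to be stiff and the mobility to be
positive. At zero temperature, the tilings supply both facts, through their
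determinantal structure and through an exact coupling for a non-local version
of the dynamics \cite{LRS,Wilson}. Neither tool survives at positive
temperature. For $d\ge3$, the bound $L^{2+o(1)}$ has accordingly been known
only for $\beta\ge C\log L$ \cite{CMST,Lacoin}. In that regime, with high
probability, not a single flip raises the energy during the life of the
droplet.

Our main result reaches exponentially higher temperatures.

\begin{maintheorem}[Informal version]\label{th:inf1}
Let $d\ge3$. If $\beta/\log\log L\to\infty$, the Glauber dynamics in a cube of
side $L$ with plus boundary conditions mixes in time at most $L^{2+o(1)}$.
\end{maintheorem}

The precise statement is Theorem \ref{th:main}. When $\beta$ is of order
$\log\log L$, bubbles and overhangs have density $(\log L)^{-O(1)}$, which is
enormous compared with the curvature $1/L$ that drives the droplet. They cannot
be treated as an error term, since a bias of that size would overwhelm the
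motion. The full conjecture concerns $\beta$ fixed as $L\to\infty$. We do not
prove it, and Remark \ref{rem:limit} explains where the method stops.

The proofs in \cite{CMST,CMT,LT} trap the interface below a deterministic
surface and need sharp fluctuation bounds in mesoscopic regions. Here we
compare the law of the dynamics with a single Gibbs measure, which describes a
tilted interface in a magnetic field of order roughly $1/L$ favoring the minus
phase. Relative to this measure, the true dynamics pushes every spin towards
plus. If the interface could be translated continuously by local moves, this
push would pay for a translation at speed roughly $1/L$. The obstacle is the
lattice: translations are discrete, and at low temperature a coordinate facet
is pinned. Our second result overcomes this obstacle, and plays the role of a
lower bound on the mobility.

\begin{maintheorem}[Informal version]\label{th:inf2}
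In the regime of Theorem \ref{th:inf1}, an Ising interface that is almost
parallel to a lattice axis can be translated along this axis at unit speed, up
to a negligible error in its law, by local moves with signed rates of size at
most $L^{o(1)}$.
\end{maintheorem}

See Theorem \ref{th:flow}. The rates are entries of the logarithm of a
triangular matrix, built from the contacts between the kinks of the interface.
They generalize the rates of the tower moves of Luby, Randall and Sinclair
\cite{LRS}. They can grow factorially with the number of kinks in contact, so
we also need a Peierls bound for a tilted interface, whose excitations cannot
be erased locally. We obtain it by cancelling each excitation against an
opposite one in an independent replica.

\section{Dynamics, conjecture and main result}

Let $\Lambda\subset\bbZ^d$ be a cube of side $L$. We write $\eta_x=1$ for a
minus spin and $\eta_x=0$ for a plus spin, and set $\eta=0$ outside $\Lambda$.
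The Gibbs measure $\pi$ gives weight $\delta=e^{-2\beta}$ to each edge whose
endpoints disagree.

Each site has a Poisson clock of rate one. When the clock at $x$ rings, a
uniform variable $U\in[0,1]$ is drawn and $\eta_x$ is set to $1$ if
$U\le p_x(\eta)$, and to $0$ otherwise. Here $p_x/(1-p_x)=\delta^{2d-2k}$,
where $k$ is the number of neighbors of $x$ with value $1$. For $\beta=\infty$
this is the majority rule, with ties decided by whether $U\le1/2$. We denote
the semigroup by $P_t$. Its generator is
\begin{equation}\label{eq:gen}
\mathcal Lf=\sum_{x\in\Lambda}(p_x-\eta_x)\nabla_xf,\qquad
\nabla_xf(\eta)=f(\eta^{x,1})-f(\eta^{x,0}),
\end{equation}
where $\eta^{x,i}$ is $\eta$ with the value at $x$ replaced by $i$. The mixing
time is
\[
\tmix=\inf\{t:\ \max_\eta\|P_t(\eta,\cdot)-\pi\|_{TV}\le1/(2e)\}.
\]

\begin{conjecture}[Lifshitz law]
For every $\beta>\beta_c(d)$, one has $\tmix=L^{2+o(1)}$.
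\end{conjecture}

\begin{theorem}\label{th:main}
For every $d\ge3$ there exists $C_0$ such that, if $L\ge C_0$ and
$C_0\log\log L\le\beta\le\infty$, then
\begin{equation}\label{eq:main}
\tmix\le L^2\exp\Big(C_0\,\frac{\log L\,\log\log L}{\beta}
+C_0\sqrt{\log L\,\log\log L}\Big).
\end{equation}
\end{theorem}

In particular, for small $\alpha>0$ there are $c>0$ and $L_0$, independent of
$\beta$, such that
\[
\tmix\le L^{2+\alpha}\qquad\text{whenever}\qquad L_0\le L\le\exp(e^{c\beta}).
\]

\subsection{Previous results}

At zero temperature, Fontes, Schonmann and Sidoravicius \cite{FSS} showed that
the droplet disappears in time $O(L^d)$. For $d=3$ and $\beta\ge C\log L$,
Caputo, Martinelli, Simenhaus and Toninelli \cite{CMST} proved that
$L^2/(c\log L)\le\tmix\le cL^2(\log L)^c$. The exponent $2$ in \eqref{eq:main}
therefore cannot be lowered uniformly in our range of $\beta$. Lacoin
\cite{Lacoin} extended their upper bound to $d\ge4$. For $\beta\ge C\log L$
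these results have smaller corrections than \eqref{eq:main}. We prove no new
lower bound.

For lozenge tilings, diffusive bounds were obtained for planar boundary heights
in \cite{CMT}, for limit shapes without frozen regions in \cite{LT,LT2}, and
for the hexagon by Aggarwal and Toninelli \cite{AT}. The last work uses limit
shapes of volume-tilted measures as barriers. Our use of a weak field is
related to that idea, although our barrier is a measure and not a surface.

At fixed temperature in $d=2$, the works \cite{MT,LMST} led to a
quasi-polynomial bound, and Ganguly and Gheissari \cite{GG} have obtained a
polynomial one. For $d\ge3$, the published bound at fixed low temperature that
we know of is $\exp(O(L^{d-2}\log^2L))$ \cite{Sug}. On the equilibrium side,
Laslier and Lubetzky \cite{LL} proved that tilted interfaces in $d=3$ converge
to the Gaussian free field at low temperature. We use tilted periodic boundary
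conditions similar to theirs, but none of their results.

\section{A tilted interface on a cylinder}

\subsection{Scales}

Larger values of $\beta$ will be handled by a simple coupling, so we assume
$C_0\log\log L\le\beta\le(\log L)^2$. Set
\begin{gather*}
R=\lceil(\log L)^{3d}\rceil,\qquad
g=\Big\lfloor\exp\min\big(\beta/10,\sqrt{\log L\log\log L}\big)\Big\rfloor,\qquad
K=\Big\lceil\frac{10^3d\log L}{\log g}\Big\rceil,\\
N=10L,\qquad\eps=\frac1{gN},\qquad H=gNR^2,\qquad M=L^{3d}.
\end{gather*}
The interface will have slope $g$, the field will have size $\eps$, and $K$
will bound the number of excitations in a cube of radius $R$. Constants $C,c$
depend on $d$ only, and not on $C_0$. Taking $C_0$ large, we have
\begin{equation}\label{eq:scales}
\beta\le R,\quad K\le\log L,\quad R^{100d}\le g\le L^{1/10},\quad
\delta\le g^{-20},\quad R^{CK}\le L^{1/10},
\end{equation}
the last inequality for each of the finitely many constants $C$ below.

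\subsection{The cylinder and its weights}

Consider the sites $x=(v,y)\in\bbZ^{d-1}\times\bbZ$ with $|v_1-v_2|\le N$. We
call $y$ the height and $\{v\}\times\bbZ$ the \emph{column} $v$. The columns
with $v_1-v_2=i$ form \emph{slice} $i$. Let $\Sigma(v)=\sum_jv_j$ and
$\one=(1,\dots,1)\in\bbZ^{d-1}$. For $u\in\bbZ^{d-1}$ with $u_1=u_2$, put
\[
\tau_u(v,y)=(v+u,\,y-g\Sigma(u)).
\]
The \emph{cylinder} is the quotient of this strip by the maps $\tau_{Nu}$. Each
slice then has $n=N^{d-2}$ columns, and $z(x)=y+g\Sigma(v)$ is well defined. By
\emph{translations} we mean the $\tau_u$ and the vertical shifts $\tau^y$. We
view configurations as periodic configurations on the strip. Sums over columns
run over a fundamental domain that is symmetric under
$v_1\leftrightarrow v_2$.

\begin{definition}
Let $e$ be a positive coordinate vector. The edge $(x,x+e)$ is
\emph{descending} if $(\eta_x,\eta_{x+e})=(1,0)$, and \emph{ascending} if
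$(\eta_x,\eta_{x+e})=(0,1)$. A vertical edge whose endpoints disagree is a
\emph{kink}. An edge is \emph{excited} if it is ascending or is a kink.
\end{definition}

Fix $\lambda\in[0,1]$. Only $\lambda=1$ matters for the dynamics, and the other
values serve in a continuity argument. Let $\theta_e=\delta^2$ for horizontal
edges, $\theta_e=\lambda\delta^2$ for vertical edges outside slice $0$, and
$\theta_e=0$ for vertical edges in slice $0$. Let
$h_v=\eps\,{\rm sgn}(v_1-v_2)$. For $M'$ large, impose $\eta=1$ on
$\{z\le-M'\}$ and $\eta=0$ on $\{z>M'\}$, and give $\eta$ the weight
\begin{equation}\label{eq:w}
w(\eta)=\prod_{e\ {\rm ascending}}\theta_e\ \cdot\exp\Big(\sum_{x=(v,y):\,|z(x)|\le M'}h_v\eta_x\Big).
\end{equation}

Every site, also in the slices $\pm N$, has as many incoming as outgoing edges.
Hence the number of descending edges minus the number of ascending edges does
not depend on $\eta$. For $\lambda=1$, \eqref{eq:w} is therefore the Ising
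model in the field $h$, conditioned so that each column of slice $0$ has
exactly one kink.

\subsection{Interface and bubbles}

Call two disagreeing edges adjacent if they lie in a common unit square. A
\emph{contour} is a connected component for this relation. It meets every
square in an even number of edges. It also misses the loops that wind around
the cylinder far above it. So it is the edge boundary of a set of sites.

A contour that contains a kink of slice $0$ separates the two ends of the
cylinder, and hence contains all kinks of slice $0$. This contour is the
\emph{interface} $\Gamma$. Any other contour is a \emph{bubble}. It bounds a
finite set, its \emph{inside}, which avoids slice $0$. We write $\hat\eta$ for
the configuration whose only contour is $\Gamma$.

For a configuration $\xi$ with finitely many disagreeing edges, let
\[
Y_v(\xi)=\sum_{y>0}\xi(v,y)-\sum_{y\le0}(1-\xi(v,y)).
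\]
For a general $\eta$, $Y_v$ stands for $Y_v(\hat\eta)$. In particular $Y_0$
locates the kink of column $0$. The next lemma is a routine low-temperature
expansion, proved in Appendix \ref{app}.

\begin{lemma}\label{lem:exp}
As $M'\to\infty$, the weights $w(\cdot)/w(Y_0=0)$ converge, on local events
intersected with $\{Y_0=j\}$, to an infinite measure $m$. It is translation
invariant, and it is a Gibbs measure for the weights \eqref{eq:w}. Its
restriction $\bbP$ to $\{Y_0=0\}$ is a probability measure. Moreover:
\begin{enumerate}[(i)]
\item $\bbP(\Gamma)$ is proportional to $W(\hat\eta)$, where
\[
W(\xi)=\prod_{e\ {\rm ascending\ in}\ \xi}\theta_e\ \cdot
\exp\Big(\sum_v\tilde h_vY_v(\xi)+\sum_A\Phi_A(\xi)\Big).
\]
Here $\tilde h_v$ is an odd function of the slice and $|\tilde h_v|\le2\eps$.
The sets $A$ are finite and connected. The functions $\Phi_A$ are translation
covariant, depend only on $\xi|_A$, vanish when $\xi|_A$ is constant, and
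satisfy $\sum_{A\ni x}e^{|A|}\|\Phi_A\|_\infty\le\lambda\delta$.
\item A bubble $\gamma$ has at most $|\gamma|^2$ sites inside. Given $\Gamma$,
a site lies inside a bubble of at least $k$ edges with probability at most
$\delta e^{-k}$.
\item $\bbE[|\Gamma|;|\Gamma|\ge L^{2d}]\le e^{-L}$. The expectation of any
function of $\Gamma$ bounded by $|\Gamma|$ is continuous in $\lambda$.
\item $W(\xi)\le W(\hat\xi)\prod_\gamma(2\delta)^{|\gamma|}$, the product being
over the bubbles of $\xi$.
\end{enumerate}
\end{lemma}

\subsection{Excited edges}

Let $Q_\rho(x)$ and the \emph{shell} $S_\rho(x)$ be the sets of sites of the
strip at $\ell^\infty$ distance at most $\rho$, respectively exactly $\rho$,
from $x$. Let $\cG$ be the event that:
\begin{enumerate}[(G1)]
\item each cube $Q_R(x)$ with $|z(x)|\le0.9M$ contains fewer than $K$ excited
edges;
\item $\Gamma\subset\{|z|\le M/10\}$;
\item no site with $|z|\le0.9M$ is inside a bubble of at least $\sqrt R$ edges.
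\end{enumerate}
For adjacent columns $u,v$, let $\Gamma_{uv}$ be the set of edges of $\Gamma$
between them. The following equilibrium estimate is proved in Section
\ref{sec:eq}.

\begin{proposition}\label{prop:eq}
For $\lambda=1$ one has $\bbP(\cG^c)\le L^{-10d}$, and
$\bbE|\Gamma_{uv}|\le3g$ for all adjacent columns $u,v$.
\end{proposition}

We record two deterministic facts. First, suppose $\eta$ is constant on a
vertical segment of $R$ sites. If one of these sites is inside a bubble, all of
them are. By Lemma \ref{lem:exp}(ii),
\begin{equation}\label{eq:segment}
\eta=\hat\eta\text{ on the segment, unless it is inside a bubble of at least }
\sqrt R\text{ edges.}
\end{equation}

Second, call a shell \emph{clean} if no excited edge has both endpoints in it.
Under (G1), if $|z(x)|\le0.8M$, the shell $S_\rho(x)$ is clean for all but $CK$
of the radii $\rho\in[2R,3R]$. For $x=(v,y)$ define the event
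\[
\cP_\rho(x)=\big\{\eta(v-\rho\one,y')=1\text{ and }\eta(v+\rho\one,y')=0
\text{ for all }|y'-y|\le\rho\big\}.
\]
On a clean shell, $\eta$ is constant along each lateral column and
non-increasing in every coordinate on the top and bottom faces. It is thus
squeezed between its values on the columns $v\pm\rho\one$, and so
\begin{equation}\label{eq:shell}
\text{if $S_\rho(x)$ is clean, then $\eta$ is constant on it or $\cP_\rho(x)$
holds.}
\end{equation}

\subsection{Translating the interface}

Let $\lambda=1$. We place the cube at
$\Lambda=(5L,L,\dots,L,0)+\{1,\dots,L\}^d$, and let $\Lambda'$ be the
concentric cube of side $3L$. Both embed in the cylinder, away from the slices
$0$ and $\pm N$, in the region where $h=\eps$. Their columns satisfy
$0\le v_j\le N$.

Let $\omega(t)$ be the probability density on $\mathbb R$ proportional to
$\exp(-\sqrt{1+t^2/H^2})$. Then $|\omega'|\le\omega/H$ and
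$|\omega''|\le2\omega/H^2$. For real $s$ with $|s|\le s_0:=2HR$, set
\[
m_s=\omega(Y_0-s)\,m.
\]
The mass $Z_s=\sum_j\omega(j-s)$ of $m_s$ satisfies $Z_s=1+O(1/H)$ and
$\partial_sZ_s=O(H^{-2})$. For $x\in\Lambda'$, let $p_x^\eps$ be the
conditional probability under $m_s$ that $\eta_x=1$, given all other spins. It
is the heat-bath probability in the field $\eps$. Put
\[
\cD_s(f)=\sum_{x\in\Lambda}m_s\big(p_x^\eps(1-p_x^\eps)\nabla_xf\big).
\]
The precise form of Theorem \ref{th:inf2}, proved in Section \ref{sec:flow}, is
the following.

\begin{theorem}\label{th:flow}
There is $C_1=C_1(d)$ such that, for $|s|\le s_0$ and every increasing
$f:\{0,1\}^\Lambda\to[0,1]$,
\[
|\partial_sm_s(f)|\le R^{C_1K}\,\cD_s(f)+L^{1/5}H^{-2}.
\]
\end{theorem}

\section{Monotonicity and relaxation inside a phase}

We run all dynamics with the same clocks and uniform variables. A field $h$
multiplies the odds $p_x/(1-p_x)$ by $e^h$. This coupling is monotone in the
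initial condition, the boundary condition and the field. In particular $P_tf$
is increasing when $f$ is.

A configuration is \emph{sparse} in a cube if each $\ell^\infty$ ball of radius
$R$ centered in the cube contains at most $k_0=\lfloor(\log L)^2\rfloor$ sites
of the cube with value $1$.

\begin{lemma}\label{lem:phase}
There is a time $t_0\le R$ with the following property. Consider the dynamics
in a cube of side at most $3L$, with boundary value $0$ and a constant field of
modulus at most $\eps$. Let $\xi_t$ start from a possibly random configuration,
and let $\xi'_t$ start from $0$. If at each time $\xi_t$ is sparse with
probability at least $1-p$, then $\xi_{t_0}=\xi'_{t_0}$ with probability at
least $1-Cp\log L-L^{-1}$.
\end{lemma}

\begin{proof}
We use \cite[Theorem 1.3]{FSS}: at zero temperature, a cube of $1$'s of side
$k$ in a sea of $0$'s disappears by time $Ck^d$ with probability at least
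$1-e^{-ck}$. Any $k_0$ sites can be covered by boxes of sides at most $2k_0$ at
mutual graph distance at least $3$, by repeatedly merging boxes that are
closer. At zero temperature the $1$'s never leave these boxes. So any $k_0$
ones disappear by time $T_0=Ck_0^d$, except with probability $k_0e^{-ck_0}$.

Call a ring \emph{atypical} if, for some values of the neighbors, its uniform
variable gives an outcome different from the zero-temperature rule. This has
probability at most $C(\delta+\eps)$. Cut time into intervals of length $T_0$.
Except with probability $e^{-R}$, no chain of successive rings at neighboring
sites reaches $x$ from distance $R$ during an interval. The final value at $x$
is then determined by the initial spins and the rings in $Q_R(x)$.

Suppose that $\xi$ is sparse at the start of an interval. If $Q_R(x)$ sees no
atypical ring, both chains end with value $0$ at $x$, up to the small
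probabilities above. So a disagreement at $x$ at the end requires a
disagreement in $Q_R(x)$ at the start and, independently, an atypical ring in
$Q_R(x)$.

Let $d_k$ be the maximum over $x$ of the probability that the chains disagree
at $x$ at time $kT_0$ and that $\xi$ is sparse at all earlier multiples of
$T_0$. By \eqref{eq:scales},
\[
d_{k+1}\le CR^{2d}T_0(\delta+\eps)\,d_k+L^{-2d}\le d_k/e+L^{-2d}.
\]
Take $t_0=\lceil2d\log L\rceil T_0$ and sum over $x$.
\end{proof}

\section{Proof of Theorem \ref{th:main}}

The plan is to follow $m_s$ as $s$ decreases from $s_0$ to $-s_0$. At the
start, $\Lambda$ lies below the interface, in the minus phase. At the end it
lies in the plus phase. Theorem \ref{th:flow} ensures that the dynamics keeps
up with this motion, and Lemma \ref{lem:phase} handles the beginning and the
end. In the next three claims, $f:\{0,1\}^\Lambda\to[0,1]$ is any increasing
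function.

\begin{claim}\label{cl:ends}
Outside an event of $m_{-s_0}$-measure $2/R$, $\eta$ is sparse in $\Lambda'$.
Outside an event of $m_{s_0}$-measure $2/R$, $1-\eta$ is sparse in $\Lambda'$.
\end{claim}

\begin{claim}\label{cl:start}
One has $\max_\eta P_{t_0}f(\eta)\le m_{s_0}(f)+C\log L/R$.
\end{claim}

\begin{claim}\label{cl:move}
If $t\ge T:=8g^2N^2R^{C_1K+3}$, then $m_{s_0}(P_tf)\le m_{-s_0}(f)+L^{-1/2}$.
\end{claim}

\begin{proof}[Proof of Theorem \ref{th:main} given the claims]
Not being sparse is an increasing event. By the three claims, at every time
after $t_0+T$, the chain started from all $1$'s is sparse with probability at
least $1-C\log L/R$. Apply Lemma \ref{lem:phase} from time $t_0+T$ on. By
monotonicity, the chains from all initial conditions coincide at time $T+2t_0$
with probability at least $1-C(\log L)^2/R$. Hence $\tmix\le T+2t_0$. Since
\[
\log(T/L^2)\le2\log g+C\,\frac{\log L\log\log L}{\log g},
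\]
this gives \eqref{eq:main} for $\beta\le(\log L)^2$.

For larger $\beta$, compare with the dynamics at inverse temperature
$(\log L)^2$. With probability tending to one, the latter has no atypical ring
in $\Lambda$ before time $T+2t_0$. On that event the two dynamics coincide for
all initial conditions, and the same bound follows.
\end{proof}

\begin{proof}[Proof of Claim \ref{cl:move}]
The update probability $p_x$ uses field $0$ and boundary value $0$. Removing
the field from $p_x^\eps$ already lowers it by at least
$\frac\eps2p_x^\eps(1-p_x^\eps)$, and lowering the boundary spins lowers it
further. Since $\nabla_xf$ does not depend on $\eta_x$, \eqref{eq:gen} gives
\begin{equation}\label{eq:drift}
m_s(\mathcal Lf)=\sum_{x\in\Lambda}m_s\big((p_x-p_x^\eps)\nabla_xf\big)
\le-\frac\eps2\,\cD_s(f).
\end{equation}
Let $s(r)$ decrease from $s_0$ at speed $\frac\eps2R^{-C_1K}$ until it reaches
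$-s_0$, which happens at time $T$, and let it stay constant afterwards. Apply
\eqref{eq:drift} and Theorem \ref{th:flow} to the increasing function
$P_{t-r}f$. This gives
\[
\frac d{dr}\,m_{s(r)}(P_{t-r}f)\ge-|s'(r)|\,L^{1/5}H^{-2}.
\]
Integrate over $[0,t]$ and use $2s_0L^{1/5}H^{-2}\le L^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Claim \ref{cl:ends}]
We first work under $\bbP$, on the event $\cG$. Let $I\subset[-M/2,M/2]$ be an
interval of $K$ heights, and suppose that $\eta=1$ on $\{v\}\times I$. Let
$v'=v-e_j$ be a column. By (G1), some layer of $I$ has no ascending edge within
distance $R$ of $\{v\}\times\{\min I\}$. In this layer all the columns
$v'-k\one$, $0\le k<K$, have value $1$. By (G1) again, one of these $K$ columns
has no kink in $I$, so it equals $1$ on all of $I$.

Starting from a column $v$ of $\Lambda'$, repeat this step along a decreasing
lattice path from $v$ to $0$, allowing for the drift along $-\one$. We reach a
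column $-k\one$, with $0\le k\le CNK$, that equals $1$ on $I$. It belongs to
slice $0$, so $Y_{-k\one}\ge\min I$. In the same way, if a column of $\Lambda'$
equals $0$ on $I$, then $Y_{k\one}\le\max I$ for some $0\le k\le CNK$.

Since $|Y_u-Y_v|\le|\Gamma_{uv}|$, Proposition \ref{prop:eq} gives
$\bbE\max_{|k|\le CNK}|Y_{k\one}|\le CgNK$. So with probability at least
$1-1/R$, $\cG$ holds and this maximum is less than $H$. Then, at heights in
$[H,M/2]$, all vertical runs of $1$'s in the columns of $\Lambda'$ are shorter
than $K$. By (G1), a cube of radius $R$ at heights in $[2H,M/3]$ meets fewer
than $K$ such runs. It thus contains at most $K^2\le k_0$ ones in these
columns. The same holds for $0$'s at the opposite heights.

Finally, $|Y_0-s|\le HR$ outside an event of $m_s$-measure $Ce^{-R}$. For
$s=\mp s_0$, the heights of $\Lambda'$ relative to $Y_0$ then lie in
$\pm[2H,M/3]$.
\end{proof}

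\begin{proof}[Proof of Claim \ref{cl:start}]
Sample $\xi$ from $m_{s_0}/Z_{s_0}$ and run three chains in $\Lambda'$ with
field $\eps$. The first starts from $\xi$ and has $\xi$ as boundary condition,
so it is stationary. The second starts from $\xi$ and has boundary value $1$.
The third starts from all $1$'s and has boundary value $1$.

The second chain dominates the first. By Claim \ref{cl:ends}, at each time its
$0$'s are sparse with probability at least $1-3/R$. Apply Lemma \ref{lem:phase}
with the roles of $0$ and $1$ exchanged: the second and third chains agree at
time $t_0$, except with probability $C\log L/R$. The first and second agree on
$\Lambda$ at that time, except with probability $e^{-L}$, since $t_0\le R$ and
$\Lambda$ is at distance $L$ from the boundary. The third chain dominates the
original dynamics in $\Lambda$ from any initial condition.
\end{proof}

\section{Proof of Theorem \ref{th:flow}}\label{sec:flow}

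\subsection{Blocks of kinks}

The height $y(a)$ and the coordinate $z(a)$ of a kink $a$ are those of its
lower endpoint. We make the kinks of $\eta$ into a directed graph as follows.
\begin{itemize}
\item If $a,b$ lie in equal or adjacent columns and $y(b)-y(a)\in\{0,1\}$, draw
an arrow $a\to b$.
\item Consider a maximal vertical run of ascending edges between two adjacent
columns. Join the kinks of these columns at the two ends of the run by arrows
in both directions.
\end{itemize}
This graph has bounded degree. A \emph{block} is a finite connected set of
kinks. Its \emph{size} is the number of its kinks plus the total length of the
runs that end at them. A set of kinks is \emph{out-closed} if no arrow leaves
it, and \emph{in-closed} if no arrow enters it. A kink $a$ in column $v$ has
\emph{charge} $q(a)=h_v$ if it is descending and $q(a)=-h_v$ if it is
ascending. We write $q(B)=\sum_{a\in B}q(a)$.

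For an out-closed block $B$, let $\eta^B$ be obtained by moving its kinks up by
one. By the first rule, this preserves all equalities and strict inequalities
between heights of kinks in equal or adjacent columns. By the second rule, it
preserves the length of each ascending run. The number of ascending edges is
thus unchanged, the constraint in slice $0$ is respected, and
\begin{equation}\label{eq:move}
w(\eta^B)=e^{q(B)}w(\eta).
\end{equation}
In $\eta^B$ the moved block is in-closed, with the same size and the same
internal arrows. Conversely, every in-closed block arises in this way from a
unique configuration.

\subsection{The rates}

Let $G$ be a non-empty finite directed graph whose vertices carry complex
charges with $\sum|q(a)|\le1/5$. Consider the triangular matrix
\[
\mathsf T_G(U,U')=e^{q(U)}\,1_{\{U\subset U'\}},
\]
indexed by the out-closed subsets of $G$. With the principal branch of the
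logarithm, define
\[
\nu(G)=e^{q(G)}\,(\log\mathsf T_G)(\emptyset,G).
\]
Subsets of $G$ are given the induced arrows and charges.

\begin{lemma}\label{lem:rates}
The function $\nu(G)$ is analytic in the charges, vanishes if $G$ is
disconnected, and satisfies $|\nu(G)|\le(C|G|)^{|G|}$. Moreover, summing over
non-empty subsets of $G$,
\begin{equation}\label{eq:balance}
\sum_{B\ \text{\rm out-closed}}\nu(B)-\sum_{B\ \text{\rm in-closed}}e^{-q(B)}\nu(B)=q(G).
\end{equation}
\end{lemma}

\begin{proof}
Write $\log\mathsf T_G$ as the Cauchy integral of
$\log\zeta\,(\zeta-\mathsf T_G)^{-1}$ over $|\zeta-1|=1/2$. The eigenvalues
$e^{q(U)}$ are at distance at least $1/4$ from this circle. The
$(\emptyset,G)$ entry of the resolvent is a sum over strictly increasing chains
of subsets. There are at most $|G|^{|G|}$ chains, each contributing at most
$C^{|G|}$. This gives analyticity and the bound.

If $G$ is a disjoint union of $G'$ and $G''$, then
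$\mathsf T_G=\mathsf T_{G'}\otimes\mathsf T_{G''}$. Its logarithm is
$\log\mathsf T_{G'}\otimes I+I\otimes\log\mathsf T_{G''}$, whose
$(\emptyset,G)$ entry is zero.

For $U\subsetneq U'$, the restriction of $\mathsf T_G$ to the sets between $U$
and $U'$ equals $e^{q(U)}\mathsf T_{U'\setminus U}$. Restriction to such an
interval commutes with the logarithm. Therefore
\[
(\log\mathsf T_G)(U,U')=e^{-q(U'\setminus U)}\nu(U'\setminus U),\qquad
(\log\mathsf T_G)(U,U)=q(U).
\]
The in-closed sets are the complements of the out-closed ones. So
\eqref{eq:balance} is the $(\emptyset,G)$ entry of the identity
$(\log\mathsf T_G)\mathsf T_G=\mathsf T_G(\log\mathsf T_G)$.
\end{proof}

\begin{remark}\label{rem:limit}
For a partially ordered set with zero charges, $\nu$ is the linear coefficient
of the order polynomial \cite{Stanley}. A chain of $k$ elements has $\nu=1/k$,
as for the tower moves of \cite{LRS}. For one element below $k$ incomparable
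ones, $\nu$ is a Bernoulli number, so factorial growth does occur. We must
allow for blocks of size $K$, which is at least of order $\log L/\beta$. The
resulting cost $K^K$ is $L^{o(1)}$ only if $\beta\gg\log\log L$. This is the
reason for the threshold in Theorem \ref{th:main}.
\end{remark}

\subsection{The divergence of the flow}

Let $a_0$ be the kink of column $0$, and let $\nu'(B)$ be the derivative of
$\nu(B)$ with respect to $q(a_0)$. It vanishes if $a_0\notin B$. By Cauchy's
estimate it obeys the same type of bound as $\nu$. A \emph{move} is a pair
$(\eta,B)$, where $B$ is an out-closed block of $\eta$ of size less than $K$
that is contained in $\{|z|\le M/2\}$. To a move we assign the signed flow
\[
J(\eta,B)=\nu(B)\,\omega(Y_0-s)+\nu'(B)\,\omega'(Y_0-s).
\]
Thus $|J|\le(CK)^K\omega(Y_0-s)$. By \eqref{eq:move}, for bounded local $f$,
\begin{equation}\label{eq:parts}
m\Big(\sum_BJ(\eta,B)\big[f(\eta^B)-f(\eta)\big]\Big)=-m(fD),
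\end{equation}
where, summing over moves,
\[
D(\eta)=\sum_BJ(\eta,B)-\sum_{(\xi,B):\ \xi^B=\eta}e^{-q(B)}J(\xi,B).
\]

Let $\cG'$ be the event that $|Y_0|\le M/10$ and that $\eta$, shifted so that
$Y_0=0$, belongs to $\cG$. By Proposition \ref{prop:eq},
$m_s(\cG'^c)\le2L^{-10d}$. On $\cG'$, each connected component of the graph of
kinks that meets $\{|z|\le0.7M\}$ has size less than $K$. Otherwise $K$ of its
excited edges would lie in a cube of radius $CK\le R$.

We compute $D$ on $\cG'$ component by component, writing $\omega$ for
$\omega(Y_0-s)$. A component $G\subset\{|z|\le M/2-1\}$ that does not contain
$a_0$ contributes $\omega\,q(G)$, by \eqref{eq:balance}. For the component of
$a_0$, differentiating \eqref{eq:balance} gives
\[
\sum_{B\ \text{out-closed}}\nu'(B)-\sum_{B\ \text{in-closed}}
e^{-q(B)}\big(\nu'(B)-1_{\{a_0\in B\}}\nu(B)\big)=1.
\]
A move raises $Y_0$ by $1_{\{a_0\in B\}}$. By Taylor's formula, this component
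contributes $\omega\,q(G)+\omega'+O(L^{1/10}H^{-2}\omega)$. Components
contained in $\{|z|>M/2+1\}$ contribute nothing.

The remaining components lie close to the levels $z=\pm M/2$. The sum of the
charges in $\{|z|\le M/2\}$ telescopes along each column, and leaves only spins
at those two levels. Hence, on $\cG'$,
\begin{equation}\label{eq:div}
D=\omega'+\omega\,\Theta+O(L^{1/10}H^{-2}\omega),\qquad\Theta=\sum_x\Theta_x.
\end{equation}
Here $x$ ranges over the at most $L^d$ sites with
$\big||z(x)|-M/2\big|\le CgK$. The term $\Theta_x$ collects the telescoped spin
at $x$ and the corrections from the components assigned to $x$, each component
being assigned to one of its kinks by a fixed local rule. We define $\Theta_x$
for all configurations by ignoring components of size at least $K$. Then
$\Theta_x$ depends only on the spins in $Q_R(x)$, and $|\Theta_x|\le L^{1/10}$.

A configuration is the start or the end of at most $N^{d-1}MC^K$ moves. So off
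$\cG'$ all terms in \eqref{eq:div} are $O(L^{4d}\omega)$. Since
$\partial_sm_s(f)=-m(\omega'f)$, we obtain, for $0\le f\le1$,
\begin{equation}\label{eq:der}
\partial_sm_s(f)=-m(fD)+m_s(f\Theta)+O(L^{1/10}H^{-2}).
\end{equation}

\subsection{The boundary term}

Take $f=1$ in \eqref{eq:parts} and \eqref{eq:der}. Since
$\partial_sZ_s=O(H^{-2})$, we get $m_s(\Theta)=O(L^{1/10}H^{-2})$.

Now take two independent samples from $m_s/Z_s$, and a site $x$ as in
\eqref{eq:div}. If both samples are in $\cG'$, some shell $S_\rho(x)$ with
$\rho\in[2R,3R]$ is clean in both. Near $x$ the two configurations $\hat\eta$
equal the same constant. By \eqref{eq:segment} and \eqref{eq:shell}, both
samples equal this constant on the shell.

Whenever the samples agree on some shell with radius in $[2R,3R]$, exchange
them inside the outermost such shell. This involution preserves the product
measure, exchanges the two values of $\Theta_x$, and does not affect $\Lambda$.
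So for $f$ as in Theorem \ref{th:flow}, the covariance of $f$ and $\Theta_x$ is
$O(L^{1/10-10d})$. Summing over $x$, we conclude that
\begin{equation}\label{eq:bdry}
m_s(f\Theta)=O(L^{1/10}H^{-2}).
\end{equation}

\subsection{From moves to single flips}

It remains to bound the left side of \eqref{eq:parts}. Configurations outside
$\cG'$ contribute $O(L^{-5d})$. Consider a move $(\eta,B)$ with $\eta\in\cG'$
that changes a spin at some $x\in\Lambda$. All changed sites lie in $Q_R(x)$.
Choose a clean shell $S_\rho(x)$ with $\rho\in[2R,3R]$. It is contained in
$\Lambda'$, and $\eta$ and $\eta^B$ agree on it and outside it.

Let $V^+$ and $V^-$ be the sets of columns where $\eta=1$ on the top and on the
bottom face of the shell. Both are down-sets for the coordinatewise order on
the face, and both agree with the constant values of the lateral columns. We
update the sites $(v,y)$ strictly inside the shell in three sweeps.
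\begin{enumerate}
\item Set to $0$ the sites with $v\notin V^+$, in decreasing order of
$\Sigma(v)+y$.
\item Set to $0$ the sites with $v\notin V^-$, in decreasing order of
$\Sigma(v)-y$.
\item Set to $1$ the sites with $v\in V^+\cap V^-$, in increasing order of
$\Sigma(v)+y$.
\end{enumerate}
At each step the new value is shared by at least $d$ neighbors: $d-1$
horizontal ones, and the one above (in the first sweep) or below (in the other
two). So the number of disagreeing edges never increases. The final
configuration is the same for $\eta$ and for $\eta^B$.

This joins $\eta$ to $\eta^B$ by a path of single flips, which flips each site
at most six times. Since $\eps R^d\ll1$, every configuration on the path has
weight at least $w(\eta)/2$.

A given flip of a given configuration is used by at most $R^{CK}$ moves.
Indeed, there are at most $CR^{d+1}$ choices of $x$ and $\rho$. Inside the
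shell, $\eta$ is determined by its at most $CK$ kinks, and $B$ is a subset of
them.

Finally, condition on the spins outside $\Lambda'$. If $w_0,w_1$ are the
weights of $\xi^{x,0}$ and $\xi^{x,1}$, this pair contributes
\[
\frac{w_0w_1}{w_0+w_1}\nabla_xf(\xi)\ge\frac12\min(w_0,w_1)\nabla_xf(\xi)
\]
to $\cD_s(f)$. Bound $|f(\eta^B)-f(\eta)|$ by the sum of the gradients along
the path, which are non-negative because $f$ is increasing. We get
$|m(fD)|\le R^{C_1K}\cD_s(f)+O(L^{-5d})$. Together with \eqref{eq:der} and
\eqref{eq:bdry}, this proves Theorem \ref{th:flow}. \qed

\section{Proof of Proposition \ref{prop:eq}}\label{sec:eq}

Let $X_v$ be the number of ascending kinks of $\Gamma$ in column $v$. The
column is \emph{simple} if $X_v=0$, that is, if $\Gamma$ has a single kink in
it. We argue by continuity in $\lambda$, from the hypothesis
\begin{equation}\label{eq:hyp}
\max_v\bbE X_v\le g^{-3},\qquad\lambda\max_{u,v}\bbE|\Gamma_{uv}|\le g^2.
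\end{equation}
It holds trivially at $\lambda=0$. We show that, for any $\lambda\in[0,1]$,
\eqref{eq:hyp} implies
\begin{equation}\label{eq:better}
\max_v\bbE X_v\le\tfrac12g^{-3},\qquad\max_{u,v}\bbE|\Gamma_{uv}|\le3g,\qquad
\bbP(\cG^c)\le L^{-10d}.
\end{equation}
By Lemma \ref{lem:exp}(iii), \eqref{eq:hyp} then holds on all of $[0,1]$, and
the proposition follows.

Assume \eqref{eq:hyp} from now on, and put $\ell=\lfloor g^{3/4}\rfloor$. We
first show that the kinks of adjacent columns are typically more than $\ell$
apart. Then we use this to bound the probability of many excitations.

\subsection{Sorting replicas}

Given configurations $\eta^1,\dots,\eta^k$, let $\eta^{[i]}_x$ be the $i$-th
largest of $\eta^1_x,\dots,\eta^k_x$. We use the following extension of the
Ahlswede--Daykin inequality \cite{AD}, due to Rinott and Saks \cite{RS} and to
Aharoni and Keich \cite{AK}.

\begin{theorem}\label{th:RS}
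Let $V$ be finite, and let $f_i,f'_i\ge0$, $1\le i\le k$, be functions on
$\{0,1\}^V$. If $\prod_if_i(\eta^i)\le\prod_if'_i(\eta^{[i]})$ for all
$\eta^1,\dots,\eta^k$, then
$\prod_i\sum_\eta f_i(\eta)\le\prod_i\sum_\eta f'_i(\eta)$.
\end{theorem}

If an edge is ascending in $a$ replicas and descending in $b$ replicas, then it
is ascending in exactly $(a-b)_+$ of the sorted ones. The field term is
unchanged by sorting. Hence $\prod_iw(\eta^i)\le\prod_iw(\eta^{[i]})$, and this
remains true after deleting on the left one factor $\theta_e$ for each edge
with $a,b\ge1$. Rearrangements of replicas are a familiar tool for random
surfaces; see \cite{Sheffield}.

We always apply Theorem \ref{th:RS} in finite volume, with all replicas
restricted to $|Y_0|\le M$, and then let $M'\to\infty$. This restriction is
preserved by sorting. The results are expressed in terms of
\[
\av E:=m(E\cap\{|Y_0|\le M\})=\bbE\,\#\{|y|\le M:\ \tau^y\eta\in E\}.
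\]
The whole space has $\av\cdot=2M+1$. All events below concern sites at heights
$|y|\le g$, in columns within distance $CN$ of the origin. Lemma
\ref{lem:exp}(ii)--(iii) gives two rules for passing between $\eta$ and
$\hat\eta$.
\begin{enumerate}[(T1)]
\item If $E$ prescribes at most $Cg$ spins, including a disagreement on some
edge, then $\av E\ge0.9\,\bbE\,\#\{y\in\bbZ:\tau^y\hat\eta\in E\}-e^{-L}$.
\item If $E$ forces $\eta$ to be constant on a vertical segment of at least $R$
sites, then requiring $\hat\eta=\eta$ on that segment changes $\av E$ by at
most $L^{-1}$. This follows from \eqref{eq:segment}.
\end{enumerate}

\subsection{Two adjacent columns}

The \emph{gap} of the pair of columns $(u,u+e_j)$ is
$\Delta_j(u)=Y_u-Y_{u+e_j}$.

\begin{claim}\label{cl:pair}
Let $v=u+e_j$ and $\Delta=\Delta_j(u)$, and let $A_{uv}$ be the number of
ascending edges in $\Gamma_{uv}$. If $\bbE\Delta_+\ge\ell/2$, then
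\[
\bbP(\Delta\le0)\le C/\bbE\Delta_++Cg^{-3},\qquad\bbE A_{uv}\le CR.
\]
\end{claim}

\begin{proof}
For $a,b\in\bbZ\cup\{\pm\infty\}$, let $E_{a,b}$ be the event that
$\eta(u,y)=1_{\{y\le a\}}$ and $\eta(v,y)=1_{\{y\le b\}}$ for all $|y|\le2R$.
There are at least $\Delta_+$ descending edges in $\Gamma_{uv}$. The expected
number of them within distance $2R+1$ of a kink of $\Gamma$ in $u$ or $v$ is at
most $CR$. So (T1) gives $\av{E_{\infty,-\infty}}\ge\frac12\bbE\Delta_+$.

For $0\le b\le R$, sorting two replicas gives
\[
\av{E_{0,b}}\av{E_{\infty,-\infty}}\le\delta^{2b}\av{E_{0,-\infty}}\av{E_{\infty,b}}.
\]
By (T2), each of the last two factors is at most the expected number of
descending kinks of $\Gamma$ in one column, plus $2/L$. Each is thus at most
$2$. By (T1), the probability that $u,v$ are simple and $-R\le\Delta\le0$ is at
most $C/\bbE\Delta_++L^{-1}$.

Let $F$ be the event that the edges between $u$ and $v$ at heights $1,\dots,R$
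are all ascending. Sorting gives
$\av F\av{E_{\infty,-\infty}}\le\delta^{2R}(2M+1)^2$. By (T1), the expected
number of ascending edges of $\Gamma_{uv}$ that begin a run of length $R$ is at
most $L^{-1}$. This covers the case $\Delta<-R$. Every other ascending edge of
$\Gamma_{uv}$ is within distance $R$ of a kink of $\Gamma$ in $u$ or $v$, which
gives the bound on $\bbE A_{uv}$.
\end{proof}

Call a pair \emph{wide} if its mean gap is at least $g$. A wide pair has
$\bbP(\Delta\le0)\le C/g$. By translation invariance and periodicity,
$\bbE(Y_v-Y_{v+u})=g\Sigma(u)$ whenever $u_1=u_2$. So all pairs in the
directions $j\ge3$ have mean gap $g$.

The pairs across the cut between slices $i$ and $i+1$ are of two types,
according to their direction $e_1$ or $e_2$. Pairs of the same type are
translates of each other, and the two mean gaps add up to $2g$. One type is
therefore wide. We must show that the field does not close the gaps of the
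other type. This is where the stiffness of the interface enters.

\subsection{Shearing along a cut}

Fix the cut between slices $i$ and $i+1$, and suppose that type $2$ is wide.
The other case follows by exchanging $v_1$ and $v_2$, which only changes the
sign of $h$. Let $V(\Gamma)$ be the set of columns $v$ of slice $i$ such that
$v$ and its neighbors are simple, $\Delta_1(v)=0$, and $\Delta_j(v)\ge1$ for
every other $j$ for which $v+e_j$ is a column.

\begin{claim}\label{cl:shear}
For $v$ in slice $i$, one has $\bbP(\Delta_1(v)<0)\le C/g$ and
$\bbP(v\in V(\Gamma))\le C\beta/g$.
\end{claim}

\begin{proof}
We work modulo vertical shifts, under which $W$ is invariant. We may restrict
to $|\Gamma|<L^{2d}$, since by Lemma \ref{lem:exp}(iii) this changes the
expectations below by negligible amounts.

Let $\xi_\Gamma$ be obtained from $\hat\eta$ by shifting all slices $i'>i$ down
by one. Across the cut, gaps of type $1$ increase by one and gaps of type $2$
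decrease by one. For $V'\subset V(\Gamma)$, let $\xi_{\Gamma,V'}$ be obtained
by then lowering the kinks of the columns of $V'$ by one. This creates no
ascending edge, so $W(\xi_{\Gamma,V'})\ge2^{-|V'|}W(\xi_\Gamma)$.

Let $n_-(\Gamma)$ be the number of type $1$ pairs across the cut that consist
of simple columns and have gap $-1$. Given $\xi=\xi_{\Gamma,V'}$, let $Z$ be
the set of $v$ in slice $i$ such that $v$ and $v+e_1$ have a single kink in
$\xi$, at the same height. Then $V'\subset Z$ and
$|Z\setminus V'|=n_-(\Gamma)$. Also, $\xi$ and $V'$ determine $\Gamma$. Hence
the sum of $2^{-|V'|-n_-(\Gamma)}$ over the preimages of any $\xi$ is at most
one.

The configuration $\xi$ may have bubbles. Each of them has an edge meeting the
slices $i-2,\dots,i+3$. Otherwise it would be a shifted component of $\Gamma$,
which is connected and meets every column. So each bubble has two kinks in a
column of the slices $i-3,\dots,i+4$. The number of bubbles is therefore at
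most $b(\Gamma)=\sum X_v$, the sum being over these columns.

All bubbles lie in $\{|z|\le M\}$, which has at most $L^{4d}$ sites. By Lemma
\ref{lem:exp}(iv), the sum of $L^{-4d\,\#\{\rm bubbles\}}W(\xi)$ over the $\xi$
with a given interface $\Gamma'$ is at most $eW(\Gamma')$. Summing over $V'$,
we obtain
\begin{equation}\label{eq:jensen}
\bbE\Big[\frac{W(\xi_\Gamma)}{W(\hat\eta)}\,(5/4)^{|V(\Gamma)|}\,
2^{-n_-(\Gamma)}\,L^{-4d\,b(\Gamma)};\ |\Gamma|<L^{2d}\Big]\le e.
\end{equation}

We now bound $\log(W(\xi_\Gamma)/W(\hat\eta))$ from below.
\begin{itemize}
\item A type $1$ pair of simple columns with negative gap loses an ascending
edge, which contributes $4\beta$. A type $2$ pair of simple columns with gap at
most $0$ gains one, which contributes $-4\beta$. Other pairs of simple columns
contribute nothing. Pairs with a non-simple column contribute at least
$-C\beta\,b(\Gamma)$ in total.
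\item The linear term changes by at most $2\eps\cdot2Nn=4n/g$.
\item By covariance, the terms $\Phi_A$ with $A$ on one side of the cut have
the same sum before and after the shift. The other terms sum to at most
$C\lambda\delta\sum_fe^{-{\rm dist}(f,\,{\rm cut})}$, where $f$ ranges over the
disagreeing edges of $\hat\eta$ and of $\xi_\Gamma$. By \eqref{eq:hyp}, this
has expectation at most $C\delta g^2n$.
\end{itemize}
Apply Jensen's inequality to \eqref{eq:jensen} and divide by $n\ge g$. Using
translation invariance, \eqref{eq:hyp}, and Claim \ref{cl:pair} for type $2$,
we find
\[
(4\beta-\log2)\,\bbP(\Delta_1(v)<0)+\log(5/4)\,\bbP(v\in V(\Gamma))\le C\beta/g.
\qedhere
\]
\end{proof}

\subsection{Sliding one kink}

Call a column $v$ \emph{regular} if all columns within $\ell^\infty$ distance
one are simple and all pairs containing $v$ have non-negative gap. By Claims
\ref{cl:pair} and \ref{cl:shear}, this fails with probability at most $C/g$.
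The kink of a regular column can be placed anywhere in the interval
\[
I_v=\big[\max_jY_{v+e_j},\ \min_jY_{v-e_j}\big].
\]
The result is again a single contour. Indeed, the disagreeing edges between two
adjacent simple columns connect their kinks, and every square meeting column
$v$ involves only simple columns.

A unit displacement within $I_v$ changes $\log W$ by at most $2\eps+2\delta$.
So positions at distance at most $g$ have weights within a factor $2$.
Conditioning on the other columns, we obtain, for probabilities restricted to
the event that $v$ is regular,
\begin{align}
\bbP(Y_v=\min I_v)&\le2\,\bbP(Y_v=\max I_v)+2/g,\label{eq:slide1}\\
\bbP(Y_v\le\min I_v+\ell)&\le2(\ell+1)\,\bbP(Y_v=\min I_v).\label{eq:slide2}
\end{align}

Return to a column $v$ of slice $i$, with type $2$ wide across the cut
$(i,i+1)$. We claim that $\bbP(\Delta_1(v)=0)\le C\beta/g$. If the pair
$(v,v+e_2)$ is absent or wide, this follows from Claim \ref{cl:shear} and the
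definition of $V(\Gamma)$. Otherwise the other type across the cut $(i-1,i)$ is
wide, namely the pair $(v-e_1,v)$. Then all pairs $(v-e_j,v)$ are wide, and the
claim follows from \eqref{eq:slide1}.

Every pair thus satisfies $\bbP(\Delta\le0)\le C\beta/g$. By \eqref{eq:slide2},
\begin{equation}\label{eq:gaps}
\bbP(\Delta\le\ell)\le C\beta g^{-1/4}.
\end{equation}
Claim \ref{cl:pair} now applies to all pairs. Hence $\bbE\Delta\ge-CR$ for all
pairs, and so $\bbE\Delta\le2g+CR$. Since $|\Gamma_{uv}|=\Delta+2A_{uv}$, the
second bound in \eqref{eq:better} follows.

\subsection{Many excited edges}

Fix $x=(v,0)$ and $\rho\in[2R,3R]$, and write $\cP=\cP_\rho(x)$. By (T2), an
occurrence of $\cP$ forces an edge of $\Gamma$ on a fixed horizontal path
between the columns $v\pm\rho\one$, up to an error $2/L$. Therefore
\begin{equation}\label{eq:pin}
\av\cP\le CRg.
\end{equation}

By \eqref{eq:gaps} and \eqref{eq:scales}, with probability at least $3/4$ all
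columns within distance $4R$ of $v$ are simple and all gaps between them exceed
$\ell$. On this event, for any column $u$ of $Q_R(x)$,
\[
Y_{v-\rho\one}>Y_u+\ell,\qquad Y_{v+\rho\one}<Y_u-\ell.
\]
Shifting $Y_u$ to the height of a given edge and using (T1), we get
\begin{equation}\label{eq:opp1}
\av{\cP\cap\{e\text{ is descending}\}}\ge1/2\qquad\text{for each edge $e$ of }Q_R(x).
\end{equation}

Next let $e$ be a vertical edge of $Q_R(x)$, in column $u$ and at height $y_e$.
For $1\le a\le\ell/4$, let $E_a$ be the event that $\cP$ holds and that, at all
heights with $|y-y_e|\le\ell/4+1$,
\[
\eta(u,y)=1_{\{y\le y_e-a\}},\qquad\eta(u-e_j,y)=1,\qquad\eta(u+e_j,y)=0,
\]
for all those $u\pm e_j$ that are columns. As before, $\av{E_a}\ge1/2$. Given
$\eta\in E_a$ and $1\le b\le\ell/4$, set $\eta=1$ in column $u$ at the heights
$y_e+1,\dots,y_e+b$. This creates exactly one ascending edge, namely $e$, and
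changes the field term by a factor at least $1/2$. Different $(\eta,a,b)$ give
different configurations. So, in the normalization of $\av\cdot$,
\begin{equation}\label{eq:opp2}
\begin{gathered}
\text{the configurations in }\cP\cap\{e\text{ is ascending}\},
\text{ weighted with the factor $\theta_e$ deleted,}\\
\text{have total weight at least }\ell^2/100.
\end{gathered}
\end{equation}
This is meaningful even when $\theta_e=0$.

Now take $K$ distinct edges of $Q_R(x)$, prescribe an excited state for each,
and let $F$ be the resulting event. We use $K+1$ replicas. The first lies in
$F$. For each prescribed edge $e$ there is one more replica, which lies in
$\cP$ and has the opposite state at $e$. It is weighted as in \eqref{eq:opp1}
if $e$ is ascending in $F$, and as in \eqref{eq:opp2} if $e$ is a descending
kink in $F$.

Each prescribed edge is ascending in one replica and descending in another, so
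one factor $\theta_e$ may be deleted for each. Since $K$ of the $K+1$ replicas
lie in $\cP$, all sorted replicas except the first and the last lie in $\cP$.
Theorem \ref{th:RS} and \eqref{eq:pin} give
\[
\av F\le(2M+1)^2\,(CRg)^{K-1}\max\big(2\delta^2,100\,\ell^{-2}\big)^K
\le(2M+1)^2\big(CRg^{-1/2}\big)^K.
\]
There are at most $(CR^d)^K$ events $F$ and at most $CN^{d-1}$ columns $v$. So
(G1) fails with probability at most $CN^{d-1}M^2g^{-K/4}\le L^{-20d}$. The
conditions (G2) and (G3) are controlled by Lemma \ref{lem:exp}(ii)--(iii). This
proves the third bound in \eqref{eq:better}.

\subsection{Conclusion}

On $\cG$, consider an ascending kink of $\Gamma$ at a site $x'$ of column $v$.
Some shell $S_\rho(x')$ with $\rho\in[2R,3R]$ is clean. The configuration is
not constant on it, because $\Gamma$ is connected and has edges both inside and
outside the shell. By \eqref{eq:shell}, $\cP_\rho(x')$ holds.

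Let $e$ be the vertical edge at $x=(v,0)$. Sorting two replicas, and using
\eqref{eq:opp1} and \eqref{eq:pin}, we get
\[
\av{\cP_\rho(x)\cap\{e\text{ is ascending}\}}\le2\delta^2\av{\cP_\rho(x)}^2
\le C\delta^2R^2g^2.
\]
Sum over $\rho$, and use Lemma \ref{lem:exp}(iii) on $\cG^c$. This gives
\[
\bbE X_v\le C\delta^2R^3g^2+L^{-1}\le\tfrac12g^{-3},
\]
which completes the proof of \eqref{eq:better}. \qed

\appendix

\section{Proof of Lemma \ref{lem:exp}}\label{app}

Start from a site inside a bubble $\gamma$ and move towards slice $0$ in the
direction $\pm e_1$. One exits through an edge of $\gamma$ after at most $N$
steps. One also exits after at most $|\gamma|$ steps, because each column
visited contains an edge of $\gamma$. So the inside has at most
$|\gamma|\min(N,|\gamma|)$ sites.

Half of the vertical edges of $\gamma$, and half of its horizontal edges, are
ascending. Its contribution to the product in \eqref{eq:w} is thus invariant
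under spin reversal, and is at most $\lambda\delta^{|\gamma|}$. Also
$|\gamma|\ge4$. Reversing the spins inside $\gamma$ erases it, and changes the
field term by a factor at most $e^{\eps N|\gamma|}\le2^{|\gamma|}$. The Peierls
argument gives (ii).

Given $\Gamma$, we write the sum over bubbles as a hard-core polymer gas in the
usual Pirogov--Sinai way \cite[Chapter 7]{FV}. Let $A(\gamma)$ be the set of
vertices of the squares that meet $\gamma$. The bubble is compatible with
$\Gamma$ exactly when $\hat\eta$ equals a constant $i$ on $A(\gamma)$. Its
activity $\zeta^i(\gamma)$ is then its weight, multiplied by the ratio of the
partition functions of its inside in the phases $1-i$ and $i$. Spin reversal
shows that the logarithm of this ratio is at most $\eps$ times the volume of
the inside, in absolute value. Therefore
\[
\zeta^i(\gamma)\le\lambda(2\delta)^{|\gamma|},\qquad
|\zeta^1(\gamma)-\zeta^0(\gamma)|\le2\eps|\gamma|^2(2\delta)^{|\gamma|}.
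\]

For $\beta$ large the Koteck\'y--Preiss criterion \cite{KP} holds. The
logarithm of the bubble partition function equals
\[
\sum_{\mathcal C}\sum_{i=0,1}\phi^i(\mathcal C)\,
1_{\{\hat\eta\equiv i\text{ on }A(\mathcal C)\}}.
\]
Here $\mathcal C$ runs over clusters of bubbles, and the connected set
$A(\mathcal C)$ is the union of their sets $A(\gamma)$. The sum of
$e^{|A(\mathcal C)|}|\phi^i(\mathcal C)|$ over the clusters with
$x\in A(\mathcal C)$ is at most $\lambda\delta^2$. Interpolating between the
two families of activities, the sum of
$|\phi^1(\mathcal C)-\phi^0(\mathcal C)|$ over the same clusters is at most
$\eps$.

From the term of each cluster subtract
\[
|A(\mathcal C)|^{-1}\sum_{x\in A(\mathcal C)}
\big[\phi^1(\mathcal C)\hat\eta_x+\phi^0(\mathcal C)(1-\hat\eta_x)\big].
\]
The remainders vanish on constant configurations and define $\Phi_A$. The
subtracted terms give a constant and replace $h$ by a field $\tilde h$ with
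$|\tilde h-h|\le\eps$. Exchanging $v_1$ and $v_2$ and reversing the spins
interchanges $\phi^0$ and $\phi^1$, so $\tilde h$ is odd. This gives the
formula in (i), up to terms from the levels $z=\pm M'$. For each $\Gamma$ those
terms differ from a constant by $o(1)$ as $M'\to\infty$. Since
$\sum_v\tilde h_v=0$, $W$ is translation invariant. The bounds above on the
insides of bubbles and on $\Phi_A$ give (iv).

The number of descending minus ascending edges is a constant
$n_0\le CgN^{d-1}$. So the product of the $\theta_e$ over the ascending edges
of $\Gamma$ is at most $\delta^{|\Gamma|-n_0}$. Pair each column $v$ with its
image under $v_1\leftrightarrow v_2$, and join the two by a staircase path.
Each pair of adjacent columns is used by at most $CN$ paths, so
\[
\Big|\sum_v\tilde h_vY_v\Big|\le C\eps N|\Gamma|\le|\Gamma|.
\]
The other terms in the exponent are at most $|\Gamma|$ in absolute value,
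uniformly in $M'$.

There are at most $C^k$ interfaces with $k$ edges and $Y_0=0$. The interface of
the configuration $1_{\{z\le0\}}$ has weight at least $e^{-Cn_0}$. Hence
\[
\bbP(|\Gamma|=k)\le e^{C\beta n_0}(C\delta)^k,
\]
uniformly in $\lambda$ and $M'$. As $\beta n_0\ll L^{2d}$, this gives the first
part of (iii). It also justifies the limit $M'\to\infty$ and, by dominated
convergence, the continuity in $\lambda$. Given $\Gamma$, the law of the
bubbles converges by the same expansion, and its limit is translation
covariant. The Gibbs property is inherited from finite volume. \qed

\end{document}
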